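\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,mathrsfs}
\numberwithin{equation}{section}

\def\R{\mathbb R}
\def\H{\mathcal H}
\def\e{\varepsilon}
\def\la{\langle}
\def\ra{\rangle}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\gr}{graph}

\title{The closure of the critical set of the area functional}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that in a closed three-manifold with an arbitrary Riemannian metric, every stationary varifold of unit mass is a limit of closed, connected, immersed minimal surfaces normalized by their areas. In particular, for every metric, closed immersed minimal surfaces are dense and a sequence of them equidistributes in the Grassmann bundle.
\end{abstract}

\maketitle

\section{Introduction}

Morse theory shows that the area functional of a closed Riemannian manifold has many critical points. It says much less about where they are, and its sharpest conclusions need a generic metric. In this paper we find all the possible asymptotic distributions of closed immersed minimal surfaces in a three-manifold, for every metric.

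Let $(M^3,g)$ be a closed, connected, smooth Riemannian manifold, and let $G_2(M)$ be its bundle of tangent two-planes. A varifold is a finite Radon measure $V$ on $G_2(M)$. It is stationary if $\int \dv_TY\,dV(x,T)=0$ for every vector field $Y$. A closed immersed surface defines a varifold, which is stationary exactly when the surface is minimal. Every weak limit of closed minimal surfaces, divided by their areas, is therefore stationary. We show that there is no other restriction.

\subsection{Theorem}\label{main}
{\em Let $g$ be any smooth metric on $M^3$, and let $V$ be a stationary varifold of mass one. There are smooth, closed, connected, immersed minimal surfaces $\Sigma_k$, converging to $M$ in the Hausdorff distance, such that
$$
\lim_{k\to\infty}\frac{1}{\area(\Sigma_k)}\int_{\Sigma_k}F(x,T_x\Sigma_k)=\int_{G_2(M)}F\,dV
$$
for every continuous function $F$ on $G_2(M)$.}
\medskip

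The surfaces have no branch points, and $V$ is not assumed to be rectifiable. The Liouville measure, which is the normalized volume of $M$ times the invariant probability measure on the fibers, is stationary by the divergence theorem. This gives:

\subsection{Corollary}\label{equid}
{\em Every closed, connected Riemannian three-manifold contains a sequence of closed, connected, immersed minimal surfaces whose tangent planes equidistribute in $G_2(M)$. In particular, the planes tangent to closed minimal surfaces are dense in $G_2(M)$.}
\medskip

Yau \cite{yau} asked whether every closed three-manifold contains infinitely many closed immersed minimal surfaces. Marques and Neves \cite{mn-infinite} and Song \cite{song} proved that it does, and their surfaces are embedded. For bumpy metrics, the multiplicity one theorem of Zhou \cite{zhou} and the index estimates of \cite{mn-index} led to the strong Morse inequalities of Marques, Montezuma and Neves \cite{mmn}. These count embedded minimal hypersurfaces by index and area, and they were the starting point of the present work.

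The distribution of minimal hypersurfaces has been studied through the Weyl law for the volume spectrum \cite{lmn}. For generic metrics, Irie, Marques and Neves \cite{imn} proved that closed embedded minimal hypersurfaces are dense. Marques, Neves and Song \cite{mns} found, again generically, a sequence whose partial sums equidistribute in $M$, and asked about equidistribution in the Grassmann bundle. De Rosa and Halavati \cite{dh} recently obtained such equidistribution for hypersurfaces that are stationary for anisotropic integrands converging to area. In the opposite direction, Song and Zhou \cite{sz} showed that generically every two-sided stable minimal hypersurface is a normalized limit of minimal hypersurfaces of large area. In hyperbolic three-manifolds, the surface subgroups of Kahn and Markovi\'c \cite{km} lead to equidistributed immersed minimal surfaces (see \cite{labourie}, \cite{ln}). For a general metric, as far as we know, density was open even for immersed surfaces.

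Corollary \ref{equid} removes the genericity assumption from the density and equidistribution theorems, and answers the question of \cite{mns}, in dimension three and in the immersed class in which Yau posed his problem. Theorem \ref{main} also gives concentration on any closed minimal surface, stable or not, and on any stationary soap film. The proof uses no min-max theory, so it is also a new solution of Yau's problem. Our surfaces do have self-intersections. We prove nothing about embedded surfaces or about higher dimensions.

The analogue of Theorem \ref{main} for geodesics is false. Three meridians of the round two-sphere meeting at equal angles form a stationary varifold, and it is not a limit of great circles.

The idea of the proof is the following. We approximate $V$ by a stationary superposition of finitely many one-parameter families of small spheres. No sphere is minimal, but at each point the mean curvature vectors cancel on average. We select about $\e^{-2}$ of the spheres. At many places where four of them almost meet, we join the four by a tiny minimal surface with four catenoidal ends. Such a junction acts as a spring that pulls the four sheets towards a common point, and it exists for both signs of the displacement. The forces therefore do not have to be balanced in advance. If the junctions are placed at random, they lock the spheres together, and the only cheap deformations left are those induced by ambient vector fields. For these, the balancing condition is the stationarity of the superposition.

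Joining surfaces by small necks under balancing conditions goes back to Kapouleas \cite{kapouleas}. The view of necks as point forces is central in the doubling constructions of Kapouleas and McGrath \cite{kmc} and of Chu and Stern \cite{cs}, which start from a given minimal surface. A sphere held in place by many small necks appears in the work of Karpukhin and Stern \cite{ks}. Our model junctions are deformations of a surface of Jorge and Meeks \cite{jm}, of the kind studied by Kato, Umehara and Yamada \cite{kuy}. A single junction is attached by the usual method of weighted spaces, as in \cite{mp}.

Section 2 fixes the notation. Section 3 approximates a stationary varifold by families of spheres. Section 4 constructs one junction. Section 5 chooses the spheres and the junctions and solves the linearized problem. Section 6 solves the nonlinear problem and proves Theorem \ref{main}.

\section{Preliminaries}

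We identify functions on $G_2(M)$ with even functions on the unit tangent bundle $UM$. We use the following notation:
\begin{itemize}
\item $|\Sigma|$ is the varifold of an immersed surface, $\|V\|$ is the projection of $V$ to $M$, and $\delta V(Y)=\int\dv_TY\,dV$;
\item $V_f$ is the measure $f(x,\nu)\,d\nu\,dx$, for a smooth even function $f$ on $UM$;
\item $\mathsf T_f(x)=\int f(x,\nu)(\mathrm{Id}-\nu\otimes\nu)\,d\nu$, so that $V_f$ is stationary if and only if $\dv \mathsf T_f=0$;
\item $\mathfrak K$ is the space of Killing fields of $M$;
\item $\mathsf p$ is parallel transport along the short geodesic between two nearby points;
\item $k_r(x,y)=r^{-3}k(d(x,y)/r)$, where $k\in C_c^\infty((-1,1))$ is even, nonnegative, and $\int_{\R^3}k(|\xi|)\,d\xi=1$.
\end{itemize}

Let $V$ be stationary. The monotonicity formula gives $\|V\|(B_r(x))\le Cr^2$ (see \cite{simon}). If $\varphi_t$ is the flow of $X$, put $Q_V(X,Y)=\frac{d}{dt}\big|_{t=0}\,\delta(\varphi_{t\#}V)(Y)$. This form is symmetric, and $Q_V(X,X)$ is the integral with respect to $V$ of
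\begin{equation}\label{second}
\sum_i|(\nabla_{e_i}X)^\perp|^2+(\dv_TX)^2-\sum_{i,j}\la\nabla_{e_i}X,e_j\ra\la\nabla_{e_j}X,e_i\ra-\sum_iR(X,e_i,e_i,X),
\end{equation}
where $e_1,e_2$ is an orthonormal basis of $T$. For the varifolds with smooth densities considered below, $Q_V(X,Y)=\int_M\la X,\mathcal L_VY\ra$ for a self-adjoint differential operator $\mathcal L_V$ of order two. If $V=V_f$ with $f>0$, its principal symbol is the quadratic form $\eta\mapsto\int\la\eta,\nu\ra^2(|\xi|^2-\la\xi,\nu\ra^2)f\,d\nu$, so it is elliptic. The kernel always contains $\mathfrak K$. We call $V$ {\em nondegenerate} if $\mathcal L_V$ is elliptic with kernel $\mathfrak K$.

Let $S$ be an embedded surface with unit normal $\nu$ and mean curvature $H$. We write $Y^\nu=\la Y,\nu\ra$. Graphs over $S$ are taken in the Fermi coordinates $(y,t)\mapsto\exp_y(t\nu)$. Let $\H(u)$ be the Euler--Lagrange operator of $\area(\gr u)$ with respect to the area measure of $S$. Then
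\begin{equation}\label{H}
\H(u)=H-\Delta u+A(y,u,\nabla u)\cdot\nabla^2u+B(y,u,\nabla u),
\end{equation}
where $A$ and $B$ are smooth and vanish at $(y,0,0)$. Let $\pi_uY=(dt-du)(Y)$, evaluated at $(y,u(y))$. This is the vertical speed of the graph under the flow of $Y$, and $\pi_0Y=Y^\nu$. The first variation formula reads
\begin{equation}\label{first}
\int_{\gr u}\dv Y=\int_S\H(u)\,\pi_uY+\text{(boundary term)},
\end{equation}
where the divergence is tangential. The left side also equals $\int_S\Gamma_Y(y,u,\nabla u)$, where $\Gamma_Y(y,t,p)$ is linear in $\nabla Y(y,t)$ with coefficients smooth in $(y,t,p)$. If $S$ is closed, the derivative of (\ref{first}) at $u=0$ is $\int_Su\,\mathcal DY$, where
$$
\mathcal DY=-\Delta Y^\nu+\mathcal EY
$$
and $\mathcal E$ is a differential operator of order one.

Besides standard elliptic theory, we quote three results.
\begin{itemize}
\item {\em The Minkowski problem} (\cite{nirenberg}, \cite{cy}). For each smooth even $f>0$ on $S^2$ there is a unique smooth, origin-symmetric convex body of positive curvature whose Gauss map sends the area measure to $f\,d\nu$. The linearized equation for the support function is self-adjoint and its kernel consists of the linear functions. Hence the body depends smoothly on $f$.
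\item {\em The nullity of $z^3$} (\cite{mr}). If $N:S^2\to S^2$ is the map $z\mapsto z^3$, the kernel of $\Delta+|\nabla N|^2$ is spanned by the three components of $N$.
\item {\em The matrix Hoeffding inequality} (\cite[Theorem 1.3]{tropp}). If $R_1,\dots,R_K$ are independent random symmetric $n\times n$ matrices with $0\le R_l\le \mathrm{Id}$, then $\|\sum_l(R_l-\mathbb ER_l)\|\geq t$ has probability at most $2n\exp(-t^2/8K)$.
\end{itemize}

\section{Stationary systems of spheres}

\subsection{Definition}
A {\em sphere system} is a finite collection of smooth embeddings $\Psi_i:S^2\times[1,2]\to M$ and nonnegative functions $\rho_i\in C_c^\infty((1,2))$. Its {\em leaves} are the spheres $S_{i,t}=\Psi_i(S^2\times\{t\})$, and we identify it with the varifold
$$
W=\sum_i\int_1^2\rho_i(t)\,|S_{i,t}|\,dt.
$$
On the image of $\Psi_i$, let $t_i$ be the second coordinate, $\nu_i=\nabla t_i/|\nabla t_i|$ and $\theta_i=\rho_i(t_i)|\nabla t_i|$. We extend $\theta_i$ by zero. The system is {\em $\beta$-rich} if for every $(x,\nu)\in UM$ there is $i$ with $\theta_i(x)>0$ and $|\nu_i(x)-\nu|<\beta$.
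\medskip

The coarea formula gives $\int F\,dW=\sum_i\int_M\theta_iF(x,\nu_i(x))\,dx$. If $W$ is stationary, then
\begin{equation}\label{balance}
\sum_i\theta_iH_i\nu_i=0,\qquad \mathcal L_WY=\sum_i\theta_i(\mathcal D_iY)\,\nu_i,
\end{equation}
where $H_i$ and $\mathcal D_i$ refer to the leaves of the $i$-th family.

\subsection{Proposition}\label{smoothing}
{\em Every stationary varifold is a weak limit of nondegenerate stationary varifolds $V_f$ with $f>0$.}

\begin{proof}
Let $V$ be stationary. Identify a plane $T$ with the orthogonal projection onto it, and put
$$
\mathsf T_r(x)=\int k_r(x,y)\,\mathsf pT\,dV(y,T).
$$
The covariant derivatives of $\mathsf p$ are $O(d(x,y))$, and $\mathsf p\nabla_xk_r=-\nabla_yk_r$. For a unit vector $\xi\in T_xM$ we get
$$
\la\dv\mathsf T_r(x),\xi\ra=-\delta V\big(k_r(x,\cdot)\,\mathsf p\xi\big)+O(r)\int k_r(x,y)\,d\|V\|(y).
$$
The first term vanishes. The second is bounded by monotonicity, and is $O(r)$ in $L^1$. Hence $\dv\mathsf T_r\to0$ in $L^4$.

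At each $x$, convolve the measure $\int k_r(x,y)\,\delta_{\mathsf pT}\,dV(y,T)$ with a smooth rotation invariant approximate identity on the fiber. If that kernel is concentrated enough in terms of $r$, we obtain smooth even functions $f_r\ge0$ with $V_{f_r}\to V$ and $\dv\mathsf T_{f_r}\to0$ in $L^4$.

The divergence of a symmetric tensor is orthogonal to $\mathfrak K$. So we can solve the elliptic system $\dv(\mathrm{Lie}_{Z_r}g)=-\dv\mathsf T_{f_r}$, with $Z_r$ smooth and $Z_r\to0$ in $W^{2,4}\subset C^1$. At each point, $p\mapsto \mathsf T_p$ is an isomorphism from quadratic forms in $\nu$ to symmetric tensors. Thus $\mathrm{Lie}_{Z_r}g=\mathsf T_{p_r}$ with $p_r\to0$ uniformly. The functions $f_r+p_r+\sup|p_r|+r$ are positive and define stationary varifolds converging to $V$.

It remains to achieve nondegeneracy. Take any nonempty $C^\infty$-open subset of $\{f>0:\dv\mathsf T_f=0\}$, and choose $f$ in it so that $\dim\ker\mathcal L_{V_f}$ is least.

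\subsection{Claim} {\em $V_f$ is nondegenerate.}
\medskip

Let $X$ be in the kernel, and let $f'$ be a smooth even function with $\dv\mathsf T_{f'}=0$. The dimension of the kernel is upper semicontinuous, so it is constant along $f+tf'$ for small $t$. There are then elements $X_t\to X$ of these kernels. Since $0=Q_{V_{f+tf'}}(X_t,X)=tQ_{V_{f'}}(X_t,X)$, we get $Q_{V_{f'}}(X,X)=0$.

As a function of the normal $\nu$, the expression (\ref{second}) is $-\la\nabla_\nu X,\nu\ra^2$ plus a polynomial of degree at most two. Let $f'$ be its fiberwise component in the spherical harmonics of degree four. Then $\mathsf T_{f'}=0$, so $\int (f')^2=0$. This means that the irreducible polynomial $|\nu|^2$ divides $\la\nabla_\nu X,\nu\ra^2$. Hence $X$ is conformal, and its flow satisfies $\varphi_t^*g=e^{2\psi_t}g$.

Now take $f'=1$. The mass of $\varphi_{t\#}V_1$ is $4\pi\int e^{2\psi_t}$, while $\int e^{3\psi_t}$ is constant. Differentiating both twice gives $0=Q_{V_1}(X,X)=-8\pi\int\dot\psi_0^2$. So $X$ is a Killing field. The claim and the proposition follow.
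\end{proof}

Given $f>0$ and a function $F$ on $G_2(M)$, let $\overline F(x)$ be the average of $F(x,\cdot)$ with respect to $f(x,\nu)\,d\nu$.

\subsection{Proposition}\label{systems}
{\em Let $V_f$ be stationary and nondegenerate, with $f>0$, and let $\beta>0$. There are stationary, nondegenerate, $\beta$-rich sphere systems $W_k$ such that, for every continuous $F$,
\begin{equation}\label{leaves}
\lim_{k\to\infty}\ \sup_{S\text{ leaf of }W_k}\ \frac{1}{\area(S)}\Big|\int_S(F-\overline F)\Big|=0.
\end{equation}}

\begin{proof}
Let $K_z\subset T_zM$ solve the Minkowski problem for $f(z,\cdot)$. Fix $\rho\in C_c^\infty((1,2))$ with $\rho\ge0$ and $\int t^2\rho=1$. For small $r$, the leaves $\exp_z(rt\,\partial K_z)$ with weight $r^{-2}\rho$ form a family with density $\theta_{z,r}$ and normal $\nu_{z,r}$.

If $z=\exp_x(r\xi)$, then $r^3\theta_{z,r}(x)$ and, on its support, $\nu_{z,r}(x)$ are smooth functions of $(x,\xi,r)$ up to $r=0$. It follows that
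$$
\int_M\theta_{z,r}(x)\,F(x,\nu_{z,r}(x))\,dz\longrightarrow\int F(x,\nu)f(x,\nu)\,d\nu\qquad(r\to0),
$$
in the norm of operators from $C^{j+1}(UM)$ to $C^j(M)$, for every $j$. Take $r_k\to0$ and replace the integral in $z$ by a sufficiently fine Riemann sum. We obtain sphere systems $W_k'$ that converge to $V_f$ in the same sense.

For $X$ small in $C^1$, the mass of $(\exp X)_\#W_k'$ is the integral of a Lagrangian in $(x,X,\nabla X)$. These Lagrangians converge smoothly to that of $V_f$. Their Euler--Lagrange operators $\mathcal G_k:C^{2,1/2}\to C^{0,1/2}$ therefore converge in $C^1$ near zero. The limit vanishes at zero and has derivative $\mathcal L_{V_f}$ there. The inverse function theorem gives $X_k\to0$ with $Z_k=\mathcal G_k(X_k)\in\mathfrak K$.

Composing $\exp X_k$ with the flow of $Z_k$ does not change the mass. The corresponding variation of $X_k$ is $Z_k+o(\|Z_k\|)$, and it is orthogonal to $\mathcal G_k(X_k)=Z_k$. So $Z_k=0$ for large $k$. By elliptic regularity $X_k\to0$ smoothly.

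The sphere systems $W_k=(\exp X_k)_\#W_k'$ are stationary and still converge to $V_f$ in the above sense. For large $k$ they are $\beta$-rich because $f>0$. They are nondegenerate because the coefficients of $\mathcal L_{W_k}$ converge to those of $\mathcal L_{V_f}$. Finally, (\ref{leaves}) follows from the choice of $K_z$, since $r_k\to0$ and $\exp X_k\to\mathrm{id}$ in $C^1$.
\end{proof}

\section{Junctions}

We begin with the Euclidean model.

\subsection{Lemma}\label{model}
{\em There exist $n^0\in(S^2)^4$ and $\beta,R_0>0$ with the following properties. If $n\in(S^2)^4$ and $|n_j-n_j^0|\le2\beta$ for all $j$, any three of the $n_j$ are independent, and there is a unique unit vector $a\in\R^4$ with positive entries such that $\sum a_jn_j=0$. There is a smooth family of complete minimal immersions $\mathbf X_n$ of a four-punctured sphere in $\R^3$, with Gauss maps $N$, such that:
\begin{itemize}
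\item[(i)] on the $j$-th end $N\to n_j$, and the end is the graph over $\{y\in n_j^\perp:|y|\geq R_0\}$ of a function $a_j\log|y|+b_j+O(|y|^{-1})$, with the corresponding bounds on derivatives;
\item[(ii)] every Jacobi field that is $O(1+|\mathbf X_n|^{1/2})$ has the form $\la\xi+c\mathbf X_n,N\ra$, with $\xi\in\R^3$ and $c\in\R$.
\end{itemize}}

\begin{proof}
Let $P,Q$ be coprime polynomials with $\max(\deg P,\deg Q)=3$, and let $G$ be a monic quartic with simple roots $z_1,\dots,z_4$. Consider
$$
\mathbf X=\mathrm{Re}\int\big(Q^2-P^2,\ i(Q^2+P^2),\ 2PQ\big)\frac{dz}{G^2}.
$$
If the residues $r_j$ at the $z_j$ are real, this is a complete minimal immersion with Gauss map $P/Q$. In the coordinate $\zeta=z-z_j$,
\begin{equation}\label{end}
\mathbf X=\mathrm{Re}(c_j/\zeta)+r_j\log|\zeta|+\text{const}+O(|\zeta|),
\end{equation}
where $c_j\neq 0$ is a null vector orthogonal to $n_j=N(z_j)$. Conformality gives $c_j\cdot r_j=0$, so $r_j=-a_jn_j$ for a real number $a_j$. The end has the form (i), and $\sum a_jn_j=0$ by the residue theorem.

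Take $P=z(z^2-\kappa)$, $Q=1+\kappa z^2$ and $G=(z^2-x)(z^2+1/x)$, with $(x,\kappa)$ real and close to $(1,0)$. The maps $z\mapsto-z$ and $z\mapsto i/z$ act on the integrand by real orthogonal matrices. So all residues are real if the one at $\sqrt x$ is. This happens when $(Q^2+P^2)/G^2$ has no residue there, that is, when
$$
x^5+5x^3-5x^2-1+(\kappa^2+2\kappa)(x-3x^3)+(\kappa^2-2\kappa)(3x^2-x^4)=0.
$$
This equation has a solution $\kappa=\frac54(x-1)+O((x-1)^2)$. The values of $P/Q$ at the ends are $\pm p$ and $\pm i/p$, where
$$
p=\frac{\sqrt x\,(x-\kappa)}{1+\kappa x}=1-(x-1)+O((x-1)^2).
$$
Fix $x\ne1$ close to $1$, and let $n^0$ be the four normals. Since $p\neq1$, any three are independent, and their sum is zero. Hence the $a_j$ are equal. They are not zero, because at $(x,\kappa)=(1,0)$ the first component of the residue at $z=1$ is $-3/8$.

We prove (ii) for this surface and all nearby ones. Their Gauss maps are close to $z^3$. By upper semicontinuity, the kernel of $\Delta+|\nabla N|^2$ on the closed sphere is spanned by the components of $N$. A Jacobi field $v$ as in (ii) is $O(|\zeta|^{-1/2})$, so $(\Delta+|\nabla N|^2)v=\sum m_j\delta_{z_j}$ for some constants $m_j$. Pairing with $N$ gives $\sum m_jn_j=0$, so $m$ is a multiple of $a$. The Jacobi field $\la\mathbf X,N\ra$ equals $-a_j\log|\zeta|+O(1)$ near $z_j$. Subtracting a multiple of it from $v$ removes the point masses, and (ii) follows.

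Now fix $z_1,z_2,z_3$ and consider the map
$$
(P,Q,z_4)\in\mathbb C^9\longmapsto(\mathrm{Im}\,r_1,\mathrm{Im}\,r_2,\mathrm{Im}\,r_3,\ n,\ |\mathrm{Re}\,r_1|)\in\R^9\times(S^2)^4\times\R
$$
between manifolds of dimension $18$. A vector in the kernel of its differential at our surface gives a single-valued variation $\dot{\mathbf X}$, whose normal part is a Jacobi field. Since $\dot n=0$, the vector $\dot c_j$ in (\ref{end}) is a complex multiple of $c_j$, and the normal part grows at most logarithmically. By (ii), $\dot{\mathbf X}-\xi-c\mathbf X=d\mathbf X(\eta)$ for a vector field $\eta$.

The variation preserves conformality, so $\eta$ is holomorphic. By (\ref{end}) it is bounded at $z_4$ and vanishes at $z_1,z_2,z_3$. Hence $\eta=0$. The last component of the map gives $c=0$. Then $P/G$ and $Q/G$ do not vary, and the vector is zero. So the map is a local diffeomorphism, and we obtain a surface for every $n$ near $n^0$. We multiply it by a real constant to normalize $a$.
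\end{proof}

From now on $\beta$ is this constant, taken so small that $|n^0_j-n^0_l|>4\beta$ for $j\neq l$. We fix a stationary, nondegenerate, $\beta$-rich sphere system $W$. Constants $c,C>0$ depend only on $(M,g)$ and $W$. The parameter $\e>0$ is always sufficiently small, and
$$
\lambda=|\log\e|,\qquad L=\lambda^5,\qquad\delta=\e^{2/5}.
$$
We write $\|v\|_{j,D}$ for the $C^{j,1/2}$ norm of a function on $D$ in the rescaled metric $\e^{-2}g$. We write $|Y|_j(x)$ for the unscaled $C^j$ norm of a vector field on $B_{2\e}(x)$.

\subsection{Definition}
A quadruple $n$ of unit vectors in $T_pM$ is {\em admissible} if some linear isometry $T_pM\to\R^3$ sends each $n_j$ to a vector at distance less than $\beta$ from $n_j^0$. A {\em junction} $e$ consists of a point $p$ and four leaves $S_j=S_{i_j,t_j}$ such that $|t_{i_j}(p)-t_j|\le L\e^2$ and the vectors $n_j=\nu_{i_j}(p)$ are admissible.
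\medskip

For each junction we fix such an isometry, so that $\mathbf X_n$, $a_j$ and $b_j$ are defined. Let $D_j\subset S_j$ be the geodesic disc of radius $\e$ centered at the point nearest to $p$, with normal coordinates $y$. Let $\bar u_j$ denote the average of a function over $\partial D_j$ in these coordinates. Fix a smooth radial function $\zeta$ on $\R^2$ that is $0$ for $|y|\le1/4$ and $1$ for $|y|\ge1/2$. Put
$$
\phi=\Delta(\zeta\log|y|),\qquad\phi_j(y)=\e^{-2}\phi(y/\e),\qquad \ell(\tau)=\min\{\log(\e/|\tau|),10\lambda\}.
$$
Note that $\int\phi=2\pi$.

In the next statement $q$ is the position of the model and $\tau$ is its size. It is essential that $\tau$ may have either sign, or vanish.

\subsection{Proposition}\label{junction}
{\em Let $u_j\in C^{2,1/2}(\overline D_j)$, $q\in T_pM$ and $\tau\in\R$ satisfy
$$
m:=\sum_j\|u_j\|_{2,D_j}+|q|+\lambda|\tau|+L\e^2\le\delta\e.
$$
There are functions $w_j$ on $\overline D_j$, constants $\sigma_j$, and a compact immersed minimal surface $\Sigma_e$ with four boundary curves, such that the following holds, with $\mathfrak f_j=\H(w_j)$.
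\begin{itemize}
\item[(a)] $\|w_j\|_{2,D_j}\le Cm$, and $w_j=u_j+\sigma_j$ on $\partial D_j$. The graphs of the $w_j$ over $\{|y|\ge\e/2\}$ form a collar of $\partial\Sigma_e$ in $\Sigma_e$.
\item[(b)] $\|\mathfrak f_j+\tau a_j\phi_j\|_{0,D_j}\le C\delta m\e^{-2}$, and
$$
\sigma_j=-\bar u_j+\la q,n_j\ra+\tau(a_j\ell(\tau)+b_j)+\varrho_j,\qquad|\varrho_j|\le C(\delta m+L\e^2).
$$
\item[(c)] The sum $\sum_j\int_{D_j}\mathfrak f_j\,\pi_{w_j}Y$ vanishes if $Y\in\mathfrak K$. For any $Y$, its absolute value is at most
$$
C\Big(\lambda^3\tau^2+\sum_j\int_{D_j}|\nabla u_j|^2+\e^4\Big)|Y|_1(p)+C\e^2(\lambda|\tau|+\e^{10})\,|Y|_2(p).
$$
\item[(d)] $\Sigma_e$ is connected if $\tau\neq0$, and consists of the graphs of the $w_j$ if $\tau=0$. Apart from a set of area $C\delta\e^2$, it consists of four graphs of slope at most $C\sqrt\delta$, each over $D_j$ minus a disc of radius $\sqrt\delta\,\e$.
\item[(e)] $w_j$ and $\sigma_j$ depend continuously on $(u,q,\tau)$, for the $C^2$ topology on functions.
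\end{itemize}}

\begin{proof}
We rescale lengths by $1/\e$ and keep the same letters until the proof of (c). Thus $D_j$ is a unit disc, $\e\le m\le\delta$, and the metric is $O(\e)$-close to the Euclidean one in Fermi coordinates, with all derivatives.

Let $\hat q=\exp_pq$, and let $(y_j,z_j)$ be its Fermi coordinates with respect to $S_j$. Then $|y_j|\le Cm$ and $z_j=\la q,n_j\ra+O(L\e)$. By the implicit function theorem there is a unique small $h_j$ such that $\H(h_j)=0$, $h_j(y_j)=z_j$, and $h_j-u_j$ is constant on $\partial D_j$. It satisfies $\|h_j\|_{2,D_j}\le Cm$ and $\Delta h_j=O(\e+\delta m)$. The mean value property gives
\begin{equation}\label{mean}
\bar h_j=\la q,n_j\ra+O(\delta m+L\e).
\end{equation}
If $\tau=0$ we take $w_j=h_j$. Suppose now that $\tau\ne0$, and put
$$
\hat\tau=|\tau|\log(1/|\tau|)\le Cm,\qquad c_j=\tau\big(a_j\log(1/|\tau|)+b_j\big).
$$

Let $n_j'$ be the unit normal of $\gr h_j$ at $\hat q$. We identify $T_{\hat q}M$ with $T_pM$ by parallel transport, so that $n'=n+O(\delta)$. Consider the surface $\exp_{\hat q}(\tau\mathbf X_{n'})$. We may assume $R_0$ is large. In Fermi coordinates the $j$-th end is the graph of a function $x_j$ over $\{r\ge2R_0|\tau|\}$, where $r=|y-y_j|$. The surface $\exp_{\hat q}((n_j')^\perp)$ is the graph of a function $l_j$. By Lemma \ref{model}(i),
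\begin{equation}\label{expansion}
x_j-l_j=c_j+\tau a_j\log r+O\big(\tau^2/r+\delta|\tau|\log(r/|\tau|)\big),
\end{equation}
and the same bound holds after applying $r^i\nabla^i$ to the error. The function $h_j-l_j$ has norm $O(\delta)$ and vanishes together with its gradient at $y_j$.

Let $\Sigma^0$ be obtained from $\exp_{\hat q}(\tau\mathbf X_{n'})$ by replacing the $j$-th end with the graph over $\overline D_j\cap\{r\ge2R_0|\tau|\}$ of
$$
x_j+\chi(r/|\tau|)(h_j-l_j)-d_j.
$$
Here $\chi$ is $0$ on $[0,3R_0]$ and $1$ on $[4R_0,\infty)$. The function $d_j$ is the radial extension of $(x_j-l_j-c_j)|_{\partial D_j}$, multiplied by $\zeta$. It is $O(\delta\hat\tau)$ by (\ref{expansion}). The boundary values of $\Sigma^0$ are $h_j+c_j$. We call the complement of the four graphs the core, and set $r=2R_0|\tau|$ on it.

The mean curvature of $\Sigma^0$ is at most $C\delta\hat\tau/r$, with the corresponding H\"older bound. To see this, magnify by $1/r$ near a given point and leave out $d_j$, whose contribution is $O(\delta\hat\tau)$. Where $r\ge4R_0|\tau|$, the magnified mean curvature is a smooth function $\Theta(\mathbf p,\psi)$ of two groups of variables. The first consists of the magnified $h_j-l_j$, the deviation of the metric from its value at $\hat q$, and the deviation of $\exp_{\hat q}$ from its differential. It has size $O(\delta r)$. The second is the magnified height of the end of $\tau\mathbf X_{n'}$ over $(n_j')^\perp$. It is small, and is $O(\hat\tau/r)$ with all derivatives. The graph of $h_j$, the model and the plane are minimal, so $\Theta(\mathbf p,0)=\Theta(0,\psi)=\Theta(0,0)=0$. Hence $|\Theta(\mathbf p,\psi)|\le C|\mathbf p||\psi|\le C\delta\hat\tau$. Where $r\le4R_0|\tau|$, the bound $C|\mathbf p|\le C\delta|\tau|$ is enough.

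We deform $\Sigma^0$ along a transverse field $\mathbf n$ that is the unit normal on the core and is $\partial_t$ for $r\ge3R_0|\tau|$. Let $\mathcal P(v)$ be the mean curvature of $\exp(v\mathbf n)$. We use H\"older norms taken at scale $r$, with weights that allow $v=O(r^{1/2})$ in $C^{2,1/2}$ and $\mathcal P(v)=O(r^{-3/2})$ in $C^{0,1/2}$. We require $v$ to be constant on each boundary circle, and $L^2$-orthogonal on the core to the four-dimensional space in Lemma \ref{model}(ii).

\subsection{Claim} {\em On this space $D\mathcal P(0)$ is invertible, and its inverse is uniformly bounded.}
\medskip

There are four free constants and four constraints, so the Fredholm index is zero. Suppose that the estimate fails along a sequence with $\e\to0$. By the Schauder estimates there are functions $v$ with $\sup r^{-1/2}|v|=1$ and $D\mathcal P(0)v\to0$. Rescale by the value $r_*$ of $r$ at a point where the supremum is attained. A subsequence converges to a nonzero limit, and there are three cases.

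If $r_*/|\tau|$ stays bounded, we get a Jacobi field as in Lemma \ref{model}(ii) that is orthogonal to itself on the core. If $r_*/|\tau|\to\infty$ and $r_*\to0$, we get a harmonic function on $\R^2\setminus\{0\}$ bounded by $r^{1/2}$. Otherwise we get a harmonic function on a punctured disc that is $O(r^{1/2})$ and constant on the boundary. In each case the limit is zero, and the claim is proved.
\medskip

We have $\|\mathcal P(0)\|\le C\delta\hat\tau$, and $\|D^2\mathcal P\|\le C|\tau|^{-1/2}$ on the ball of radius $c|\tau|^{1/2}$. Since $\delta\hat\tau|\tau|^{-1/2}\le C\delta$, the contraction principle gives a unique solution of $\mathcal P(v)=0$ with $\|v\|\le C\delta\hat\tau$. It defines $\Sigma_e$.

Where $r\ge4R_0|\tau|$, the surface $\Sigma_e$ is the graph of $\hat w_j=h_j+x_j-l_j-d_j+v$. Put
$$
w_j=h_j+c_j+\zeta\,(\hat w_j-h_j-c_j).
$$
By (\ref{expansion}), $w_j=h_j+c_j+\tau a_j\zeta\log|y|+O(\delta\hat\tau)$ in $C^{2,1/2}$. With $\H(h_j)=0$ and (\ref{mean}), this gives (a) and (b). The function $\hat w_j$ has bounded slope, and
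\begin{equation}\label{neck}
|\hat w_j-w_j|+r|\nabla(\hat w_j-w_j)|+r|\nabla(w_j-h_j)|\le C\hat\tau,
\end{equation}
which gives (d). Property (e) follows from these estimates at $\tau=0$. At $\tau\ne0$ it follows from the Arzel\`a--Ascoli theorem and the uniqueness of $h_j$ and $v$.

For (c) we return to the original scale, where $\hat\tau=|\tau|\log(\e/|\tau|)$. The surface $\Sigma_e$ is minimal and has the same collar as the four graphs. So (\ref{first}) gives
$$
\sum_j\int_{D_j}\mathfrak f_j\,\pi_{w_j}Y=\sum_j\int_{\gr w_j}\dv Y-\int_{\Sigma_e}\dv Y.
$$
This vanishes for a Killing field. In general, the parts with $r\le4R_0|\tau|$ contribute at most $C\tau^2|Y|_1$. On the rest we compare the integrands $\Gamma_Y$ of $w_j$ and $\hat w_j$, in the coordinates $y$. Their difference is $\partial_p\Gamma_Y(0,0,0)\cdot\nabla(w_j-\hat w_j)$ plus an error. By (\ref{neck}) the error is at most
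$$
C\big(|\nabla h_j|+\hat\tau/r\big)(\hat\tau/r)\,|Y|_1+C\e(\hat\tau/r)\,|Y|_2.
$$
The main term integrates to a term on the inner circle of size $C|\tau|\hat\tau|Y|_1$. The total is at most
$$
C\Big(\hat\tau^2\log(\e/|\tau|)+\sum_j\int_{D_j}|\nabla h_j|^2\Big)|Y|_1+C\e^2\hat\tau\,|Y|_2.
$$
Testing $\H(h_j)=0$ with $h_j-u_j$ minus its boundary value gives $\int|\nabla h_j|^2\le C\int|\nabla u_j|^2+C\e^4$. We obtain (c) by treating the cases $|\tau|\ge\e^{11}$ and $|\tau|<\e^{11}$ separately.
\end{proof}

\section{The linearized problem}

Put
$$
K=\lceil L^7\rceil,\qquad s_0=K^3\e,\qquad E=L^3s_0,\qquad s=L^4s_0.
$$
Each of $s_0,E,s$ lies between $\e$ and $\lambda^C\e$.

Let $t_{i,0}=1$. For $k\ge1$, let $t_{i,k}$ be the least $t$ with $\int_1^t\rho_i=k\e^2$, as long as there is one. The leaves $S=S_{i,t_{i,k}}$ with $k\ge1$ are the {\em sheets}. Functions $u,v$ are defined on the disjoint union of the sheets, and
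$$
(u,v)=\e^2\sum_S\int_Suv.
$$
The distribution functions of $\e^2\sum_{k\geq 1}\delta_{t_{i,k}}$ and $\rho_i\,dt$ differ by at most $\e^2$. Integrating by parts in $t$, we get, for the sheets of the $i$-th family,
\begin{equation}\label{quadrature}
\Big|\e^2\sum_S\int_S\psi-\int_M\theta_i\psi\Big|\le C\e^2\|\psi\|_{W^{1,1}}.
\end{equation}

The {\em slab} of $S=S_{i,t_{i,k}}$ is $\Omega_S=\Psi_i(S^2\times I_S)$, where
$$
I_S=\big(\max\{t_{i,k-1},\,t_{i,k}-L\e^2\},\ t_{i,k}\big].
$$
Thus $c\e^2\le|I_S|\le L\e^2$, and the slabs of one family are disjoint. A ball of radius $r\ge\e$ meets at most $Cr\e^{-2}$ slabs. Let $\theta_i^\e$ be equal to $\e^2|I_S|^{-1}|\nabla t_i|$ on each slab $\Omega_S$ of the $i$-th family, and to zero elsewhere. Then
\begin{equation}\label{density}
|\theta_i^\e-\theta_i|\le C/L.
\end{equation}
Indeed, if $t_{i,k}-t_{i,k-1}\le L\e^2$, then $\e^2|I_S|^{-1}$ is the mean of $\rho_i$ on $I_S$. At all other values of $t$, both densities are $O(1/L)$ because $\rho_i$ is Lipschitz.

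By compactness, $\beta$-richness holds with $\theta_i(x)\geq c$ in place of $\theta_i(x)>0$. So every $x$ lies in slabs of thickness at most $C\e^2$ whose normals $\nu_i(x)$ come within distance less than $\beta$ of any given unit vector.

For a function $u$ on the sheets, a vector field $X$ on $M$, and a family $\tau=(\tau_e)$ indexed by junctions with base points $p_e$, we set
$$
\|u\|_*^2=\sup_B\frac{\e^2}{s^3}\sum_S\int_{S\cap B}u^2,\qquad
\|X\|_*^2=\sup_B\frac1{s^3}\int_B|X|^2,\qquad
\|\tau\|_*^2=\sup_B\frac{\e^2}{s^3}\sum_{p_e\in B}|\tau_e|^2.
$$
Here $B$ runs over the balls of radius $s$. We write $[u]_j(y)=\|u\|_{j,D}$, where $D$ is the geodesic disc of radius $2\e$ about $y$ in its sheet.

We extend $u$ from each sheet to its slab as a function $\hat u_S$ independent of $t$. Let $X_u(x)\in T_xM$ minimize
$$
\sum_{S:\,x\in\Omega_S}\big(\hat u_S(x)-\la X,\nu_{i(S)}(x)\ra\big)^2,
$$
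where $i(S)$ is the family of $S$, and let $\mathsf r_u(x)$ be the minimum. The quantity
$$
\mathsf d(u)=\sup_B\Big(s^{-3}\int_B\mathsf r_u\Big)^{1/2}
$$
measures how far $u$ is from being induced by an ambient vector field. Since $|I_S|\ge c\e^2$,
\begin{equation}\label{uX}
\|u\|_*\le C(\|X_u\|_*+\mathsf d(u)).
\end{equation}
The {\em gap} of $u$ at a junction $e$ between sheets is $\gamma_e(u)=\sum_ja_{e,j}\bar u_{e,j}$.

\subsection{Proposition}\label{korn}
{\em There is a finite set of junctions between sheets such that the discs $D_{e,j}$ on any one sheet are disjoint, and every $u\in C^1$ satisfies
$$
\mathsf d(u)\le C\lambda^3s_0\big(\|\nabla u\|_*+\|\gamma(u)\|_*\big)+CL^{-1}\|u\|_*.
$$}

\begin{proof}
Consider real numbers $U=(U_S)$ indexed by the sheets. Call a quadruple of sheets admissible at $x$ if their slabs contain $x$ and their normals $\nu_{i(S)}(x)$ are admissible. For such a quadruple put $\gamma_x(U)=\sum_ja_jU_{S_j}$.

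\subsection{Claim}\label{algebra} {\em For every $x$,
$$
\min_X\sum_{S:\,x\in\Omega_S}\big(U_S-\la X,\nu_{i(S)}(x)\ra\big)^2\le C\sum\gamma_x(U)^2,
$$
where the last sum is over the quadruples admissible at $x$.}
\medskip

For a single quadruple, the least squares vector has residual $|\gamma_x(U)|$. Any three of its normals are uniformly independent. So if two quadruples share three sheets, their vectors differ by at most a constant times the sum of the residuals.

Identify $T_xM$ with $\R^3$. For $R\in SO(3)$, the quadruples whose $j$-th normal is at distance less than $\beta$ from $Rn_j^0$ for each $j$ form a nonempty product set. Any two of them are joined by changing one sheet at a time. The sets for nearby rotations intersect, and $SO(3)$ is connected. So the union of all these sets is connected under such changes. It involves every sheet whose slab contains $x$. The number of those sheets is bounded, and the claim follows.
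\medskip

Cover $M$ by balls $B$ of radius $s_0$ such that the balls $20B$ have bounded overlap. Fix one of them and four families. Let $G\subset B$ be the set of points at which these families provide an admissible quadruple, and suppose $G\neq\emptyset$. In normal coordinates on $B$, choose a unit vector $\xi$ uniformly transverse to the leaves of the four families. Let $h=C_1L\e^2$, with $C_1$ a large constant. A {\em row} is a set $(x_0+h\mathbb Z\xi)\cap G$. Each of its points defines a junction, and by the choice of $h$ no sheet is used twice.

Choose $x_0$ uniformly in the cylinder with axis $\xi$, radius $s_0$ and height $h$. The quadratic form $R(U)=\sum_{x\in\text{row}}\gamma_x(U)^2$ involves at most $\e^{-2}$ sheets, and
$$
0\le R(U)\le|U|^2,\qquad \mathbb ER(U)=\frac1{\pi s_0^2h}\int_G\gamma_x(U)^2\,dx.
$$
Here $|U|^2$ is the sum of $U_S^2$ over the sheets whose slabs meet $B$. Take $K$ independent rows. By the matrix Hoeffding inequality, with probability at least $3/4$ we have, for all $U$,
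\begin{equation}\label{sample}
\int_G\gamma_x(U)^2\,dx\le CLs_0^2\e^2\Big(\frac1K\sum_{x\in\text{rows}}\gamma_x(U)^2+\sqrt{\lambda/K}\,|U|^2\Big).
\end{equation}

We make these choices in turn for all balls and all quadruples of families. At each step at most $CK$ earlier rows meet $2B$, and each lies on a curve of length at most $Cs_0$. A new line passes within $10\e$ of a given such curve with probability at most $C\e/s_0$. So the probability that a new row comes within $10\e$ of another row, old or new, is at most $CK^2\e/s_0=C/K$. We can therefore arrange (\ref{sample}) at every step while keeping distinct rows $10\e$ apart. Two junctions that share a sheet lie in distinct rows, so their discs are disjoint.

Given $u$ and $B$, let $U_S$ be the mean of $u$ on a geodesic disc of $S$ of radius $10s_0$ centered in $2B$. The Poincar\'e inequality, and its logarithmic version for circle averages in dimension two, give
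$$
\int_{\Omega_S\cap B}(\hat u_S-U_S)^2\le CL\e^2s_0^2\int_{S\cap20B}|\nabla u|^2,\qquad(\bar u_{e,j}-U_S)^2\le C\lambda\int_{S\cap20B}|\nabla u|^2,
$$
whenever $p_e\in B$ and $D_{e,j}\subset S$. Also $s_0^2U_S^2\le C\int_{S\cap20B}u^2$. Each sheet occurs at most $K$ times in the sum in (\ref{sample}). Together with Claim \ref{algebra}, this yields
\begin{multline*}
\int_B\mathsf r_u\le CL\lambda s_0^2\,\e^2\Big(\sum_S\int_{S\cap20B}|\nabla u|^2+\sum_{p_e\in B}\gamma_e(u)^2\Big)\\+CL\sqrt{\lambda/K}\,\e^2\sum_S\int_{S\cap20B}u^2.
\end{multline*}
We sum over the balls $B$ that meet a given ball of radius $s$. The result follows because $L\lambda=\lambda^6$ and $L\sqrt{\lambda/K}\le L^{-2}$.
\end{proof}

We fix this set of junctions and put $\mathsf S\tau=\sum_{e,j}\tau_ea_{e,j}\phi_{e,j}$. Since the discs on a sheet are disjoint, a ball of radius $\e$ contains at most $C/\e$ of the points $p_e$. In particular, the constant family $1$ has $\|\cdot\|_*$ norm at most $C/\e$. A function bounded by $c_e$ on each $D_{e,j}$, and zero elsewhere, has $\|\cdot\|_*$ norm at most $C\e\|c\|_*$.

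Next we turn functions on the sheets into smooth vector fields. Define
\begin{gather*}
\mathsf A_\e(x)=\e^2\sum_S\int_Sk_\e(x,y)\,\mathsf p\nu(y)\otimes\mathsf p\nu(y)\,dy,\\
\mathsf Jv(x)=\mathsf A_\e(x)^{-1}\,\e^2\sum_S\int_Sk_\e(x,y)\,v(y)\,\mathsf p\nu(y)\,dy.
\end{gather*}
By (\ref{quadrature}), $\mathsf A_\e=\mathsf A+O(\e)$, where $\mathsf A=\sum\theta_i\nu_i\otimes\nu_i$ is positive definite. Also $|\nabla^j\mathsf A_\e|\le C\e^{-j}$. Hence $|\nabla^j\mathsf Jv(x)|\le C\e^{-j}\sup_{B_\e(x)}|v|$ for $j\le 3$.

\subsection{Lemma}\label{J}
{\em {\rm(i)} For $j\le3$ we have $|\nabla^j(\mathsf J(Y^\nu)-Y)|\le C\e^{2-j}|Y|_{5}$.

{\rm(ii)} Let $\mathcal C$ be a linear functional on smooth vector fields such that $|\mathcal C(Y)|\le(b,|Y|_0+\e|Y|_1)$, for a function $b\geq0$ on the sheets. Then $\mathcal C(\mathsf Jv)=(\mathcal C^\sharp,v)$ for a smooth function $\mathcal C^\sharp$, and
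$$
\|[\mathcal C^\sharp]_0\|_*\le C\|b\|_*,\qquad\sup|\mathcal C^\sharp|\le C\sup b.
$$}

\begin{proof}
(i) The field $\mathsf A_\e(\mathsf J(Y^\nu)-Y)$ at $x$ is
$$
\e^2\sum_S\int_Sk_\e(x,y)\,\la\mathsf pY(y)-Y(x),\mathsf p\nu(y)\ra\,\mathsf p\nu(y)\,dy.
$$
The $j$-th derivative in $x$ of the integrand has $W^{1,1}$ norm $O(\e^{-j}|Y|_5)$ in $y$. By (\ref{quadrature}), we may replace the sum by integrals against the $\theta_i$. After the substitution $y=\exp_x(\e\xi)$, these are smooth in $(x,\e)$. They vanish to second order at $\e=0$ because $k$ is even.

(ii) We have $\mathcal C^\sharp(y)=\mathcal C\big(\mathsf A_\e^{-1}k_\e(\cdot,y)\,\mathsf p\nu(y)\big)$. So $[\mathcal C^\sharp]_0(y)\le C\e^{-3}(b,1_{B_{6\e}(y)})$. Both bounds follow, since $(1,1_{B_{6\e}(y)})\le C\e^3$.
\end{proof}

Let $\Pi$ be the orthogonal projection onto $\mathfrak K$ for the inner product $\int\la\mathsf AX,Y\ra$. The operator $\mathcal L=\mathcal L_W+\mathsf A\Pi$ is invertible, because $W$ is nondegenerate. We call $Y$ a {\em Green field} if $\mathcal LY$ is supported in a ball $B_s(x_0)$ and $\|\mathcal LY\|_{L^2}\le s^{-3/2}$. Thus
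\begin{equation}\label{dual}
\|X\|_*=\sup\Big\{\int_M\la X,\mathcal LY\ra:\ Y\text{ is a Green field}\Big\}.
\end{equation}
Given functions $\psi_i$ on $M$, let $\mathsf P\psi$ be the function on the sheets obtained by averaging $\psi_{i(S)}$ over $t\in I_S$. Write $\hat u_i$ for the function equal to $\hat u_S$ on each slab of the $i$-th family. The coarea formula gives
\begin{equation}\label{coarea}
(u,\mathsf P\psi)=\sum_i\int_M\theta_i^\e\,\hat u_i\,\psi_i\,\big(1+O(L\e^2)\big).
\end{equation}

\subsection{Lemma}\label{green}
{\em Let $Y$ be a Green field. Put $v=\mathsf P(Y^\nu)$, $Z=\mathsf Jv$ and $\omega(x)=\e^{-3/2}\|Y\|_{W^{2,2}(B_{10\e}(x))}$. Let $B$ run over a cover of $M$ by balls of radius $s$ with bounded overlap. Then:
\begin{itemize}
\item[(i)] $|v-Z^\nu|\le CL\e^2\omega$, $\ |Z|_2+\e|Z|_3\le CL\omega$, and $\|Z-Y\|_{W^{1,2}(B)}\le CL\e\|Y\|_{W^{2,2}(2B)}$;
\item[(ii)] $\sum_Bs^{3/2}\|Y\|_{W^{2,2}(2B)}\le C\lambda$ and $\sum_Bs^3\|Z\|_{C^1(2B)}\le C$;
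\item[(iii)] $(|u|,\omega)\le C\lambda\|u\|_*$ and $\e^2\sum_e|\tau_e|\,\omega(p_e)\le C\lambda\e^{-1}\|\tau\|_*$, for all $u$ and $\tau$;
\item[(iv)] $|(\mathsf S\tau,v)|+|(\mathsf S\tau,Z^\nu)|\le CL\lambda\e\|\tau\|_*$.
\end{itemize}}

\begin{proof}
Use normal coordinates and the radially parallel frame at a point $x$. Let $Y_x$ be the affine field with the same mean and mean gradient as $Y$ on $B_{10\e}(x)$. Its $C^5$ norm is bounded by a constant times the mean of $|Y|+|\nabla Y|$, hence by $C\omega(x)$. The Poincar\'e and Sobolev inequalities give, on this ball,
$$
\sup|Y-Y_x|\le C\e^2\omega(x),\qquad\|\nabla(Y-Y_x)\|_{L^2}\le C\e^{5/2}\omega(x).
$$
Hence $|v-Y_x^\nu|\le CL\e^2\omega(x)$ on $B_{5\e}(x)$. By Lemma \ref{J}(i),
\begin{equation}\label{affine}
|Z-Y_x|_j(x)\le CL\e^{2-j}\omega(x)\qquad(j\le3).
\end{equation}
This proves (i).

The inverse of $\mathcal L$ is a pseudodifferential operator of order $-2$. So $\|Y\|_{W^{2,2}}\le Cs^{-3/2}$, and $|\nabla^jY|\le Cr^{-1-j}$ at distance $r\ge2s$ from $x_0$, for $j\le 2$. The first bound in (ii) follows. By (\ref{affine}), $|Z|_1\le Cr^{-2}$ at distance $r\ge3s$. By (\ref{affine}) and the embedding $W^{2,2}\subset W^{1,6}$, we have $|Z|_1\le CL\e^{-1/2}s^{-3/2}\le s^{-3}$ everywhere. This gives the second bound. Part (iii) follows from (ii) and the Cauchy--Schwarz inequality on each $B$.

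For (iv), take $x=p_e$. Since $\phi$ is radial, $\int\phi_{e,j}v$ and $\int\phi_{e,j}Z^\nu$ both equal
$$
2\pi\la Y_x(p_e),n_{e,j}\ra+O(L\e^2\omega(p_e)).
$$
Now use $\sum_ja_{e,j}n_{e,j}=0$ and (iii).
\end{proof}

For a function $u$ on the sheets, define the functionals
$$
\mathcal E_u(Y)=(u,\mathcal EY),\qquad\mathcal K_u(Y)=(u,(\Pi Y)^\nu).
$$
Slabs of thickness at most $C\e^2$ cover $M$, so $\int_M|Y|\le C(1,|Y|_0)$. Lemma \ref{J}(ii) therefore applies to both, and
\begin{equation}\label{lower}
\|[\mathcal E_u^\sharp]_0\|_*+\|[\mathcal K_u^\sharp]_0\|_*\le C\e^{-1}\|u\|_*.
\end{equation}
Our linear operator is
$$
\mathcal A(u,\tau)=-\Delta u+\mathsf S\tau+\mathcal E_u^\sharp+\mathcal K_u^\sharp.
$$

\subsection{Proposition}\label{linear}
{\em Let $\ell_e\in[\lambda/4,11\lambda]$. Suppose that $\Phi\in C^{0,1/2}$ and $\varrho=(\varrho_e)$ satisfy
$$
\|[\Phi+H]_0\|_*\le L^{-1},\qquad\|\varrho\|_*\le s_0,\qquad|(\Phi,\mathsf P(Y^\nu))|\le\lambda^4E^2
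$$
for every Green field $Y$. Then the system
$$
\mathcal A(u,\tau)=\Phi,\qquad\gamma_e(u)=\ell_e\tau_e+\varrho_e
$$
has a unique solution with $u\in C^{2,1/2}$. It satisfies
$$
\|\nabla u\|_*+\|\tau\|_*\le E,\qquad\|[u]_2\|_*\le\lambda^C\e^2.
$$}

\begin{proof}
The system is Fredholm of index zero. We estimate solutions of the given system ($\kappa=1$) and of the homogeneous one ($\kappa=0$) together. Put
$$
\mathsf e=\|\nabla u\|_*+\|\tau\|_*,\qquad N=\mathsf e+\kappa E,\qquad\mu=\|u\|_*+\|X_u\|_*.
$$
Since $\|\gamma(u)\|_*\le C\lambda N$, Proposition \ref{korn} gives
\begin{equation}\label{d}
\mathsf d(u)\le L^{-2}EN+CL^{-1}\mu.
\end{equation}

\subsection{Claim}\label{large} {\em $\mu\le C\lambda^4EN$.}
\medskip

Let $Y,v,Z$ be as in Lemma \ref{green}. Then
$$
(\mathcal A(u,\tau),v)=\big(u,\,-\Delta v+\mathcal EZ+(\Pi Z)^\nu\big)+(\mathsf S\tau,v).
$$
The Laplacians of the leaves in one slab have coefficients that differ by $O(L\e^2)$. By Lemma \ref{green} and (\ref{coarea}), the right side therefore equals
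$$
\sum_i\int_M\theta_i^\e\,\hat u_i\,\big(\mathcal D_iY+\la\Pi Y,\nu_i\ra\big)+O\big(\e^{1/2}\mu+L\lambda\e N\big).
$$
We replace $\hat u_i$ by $\la X_u,\nu_i\ra$, and then $\theta_i^\e$ by $\theta_i$. By Lemma \ref{green}(ii) and (\ref{density}), the errors are at most $C\lambda\,\mathsf d(u)$ and $C\lambda\mu/L$. By (\ref{balance}), what remains is $\int\la X_u,\mathcal LY\ra$. Now (\ref{dual}) and (\ref{uX}) give
$$
\mu\le C\kappa\lambda^4E^2+C\lambda\big(\mathsf d(u)+\mu/L\big)+CL\lambda\e N.
$$
The claim follows from (\ref{d}), because $\lambda/L\to0$.

\subsection{Claim}\label{small} {\em $\mathsf e^2\le C\big(\mu^2/s^2+\kappa s_0^2+\kappa\,\mathsf d(u)+\kappa\mu/L\big)$.}
\medskip

Let $\chi$ be a cutoff equal to $1$ on $B_s(x)$, supported in $B_{2s}(x)$, with $|\nabla\chi|\le C/s$. We pair the first equation with $\chi^2u$. The first term satisfies
$$
(-\Delta u,\chi^2u)\ge(\chi^2,|\nabla u|^2)-Cs^3\mathsf e\mu/s.
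$$
On each disc,
$$
\int\phi_{e,j}\chi^2u=2\pi\chi(p_e)^2\bar u_{e,j}+O\big(\|\nabla u\|_{L^2(D_{e,j})}+s^{-1}\|u\|_{L^2(D_{e,j})}\big).
$$
With the second equation this gives
$$
(\mathsf S\tau,\chi^2u)\ge\lambda\e^2\sum_e\chi(p_e)^2\tau_e^2-Cs^3\|\tau\|_*\big(\|\nabla u\|_*+\mu/s+\kappa s_0\big).
$$
By (\ref{lower}), the remaining terms of $\mathcal A$ contribute at most $Cs^3\mu^2/\e\le Cs^3\mu^2/s^2$.

If $\kappa=1$, the function $\Phi+H$ contributes at most $Cs^3\mu/L$. By (\ref{coarea}) and (\ref{density}),
$$
(H,\chi^2u)=\int_M\chi^2\Big\la X_u,\sum_i\theta_iH_i\nu_i\Big\ra+O\big(s^3(\mathsf d(u)+\mu/L)\big),
$$
and the integral vanishes by (\ref{balance}). We divide by $s^3$ and take the supremum over $x$. The term $C\|\tau\|_*\|\nabla u\|_*$ is absorbed by $\|\nabla u\|_*^2+\lambda\|\tau\|_*^2$, and the claim follows.
\medskip

Recall that $s=LE$ and $L=\lambda^5$. Claim \ref{large} and (\ref{d}) give $\mu/s\le CN/\lambda$ and $\mathsf d(u)+\mu/L\le CEN/\lambda$. Then Claim \ref{small} gives $\mathsf e^2\le CN^2/\lambda$. Hence $\mathsf e\le\kappa E$ and $\mu\le C\kappa\lambda^4E^2$.

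The case $\kappa=0$ proves uniqueness, and hence existence. In the case $\kappa=1$, the interior Schauder estimates at scale $\e$ give
$$
\|[u]_2\|_*\le C\big(\|u\|_*+\e^2\|[\Delta u]_0\|_*\big)\le C\big(\mu+\e^2+\e\|\tau\|_*\big)\le\lambda^C\e^2.\qedhere
$$
\end{proof}

\section{Construction of the minimal surfaces}

\subsection{Theorem}\label{gluing}
{\em Let $W$ be a stationary, nondegenerate, $\beta$-rich sphere system. For every small $\e$ there are a closed, connected, immersed minimal surface $\Sigma_\e$ and a nonempty finite set $\mathscr S_\e$ of leaves such that, for every continuous $F$ on $G_2(M)$,
$$
\lim_{\e\to0}\frac1{\#\mathscr S_\e}\Big(\int_{\Sigma_\e}F-\sum_{S\in\mathscr S_\e}\int_SF\Big)=0.
$$}

\begin{proof}
Let $\mathcal O$ be the set of triples $(u,q,\tau)$, with $u\in C^{2,1/2}$ on the sheets, $q_e\in T_{p_e}M$ and $\tau_e\in\R$, such that
$$
\|\nabla u\|_*+\|\tau\|_*\le E,\qquad\|[u]_2\|_*+\e\|q\|_*\le\e^{2-1/20}.
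$$
It is convex, and compact when $u$ is given the $C^2$ topology.

Let $(u,q,\tau)\in\mathcal O$, and let $m_e$ be the quantity $m$ of Proposition \ref{junction} at the junction $e$. Then $\|m\|_*\le C\e^{1-1/20}$. Keeping a single term in the definition of the norm, we get
$$
m_e\le s^{3/2}\e^{-1}\|m\|_*\le\lambda^C\e^{3/2-1/20}\le\delta\e.
$$
In the same way $[u]_2\le\delta\e$ everywhere. So Proposition \ref{junction} applies at every junction. Let $\mathfrak f=\sum_{e,j}\mathfrak f_{e,j}$, where each term is extended by zero, and put
$$
\mathcal F=\H(u)-\mathfrak f=H-\Delta u+\mathsf S\tau+\mathcal N.
$$
This defines $\mathcal N$. By (\ref{H}) and Proposition \ref{junction}(b),
\begin{equation}\label{N}
\|\H(u)\|_*+\|\mathfrak f\|_*\le C\e^{-1/20},\qquad\|[\mathcal N]_0\|_*\le C\delta\e^{-1/20}\le\e^{1/3}.
\end{equation}

We want $\mathcal F=0$ and $\sigma_{e,j}=0$. The bound on $\mathcal N$ is far too weak for the last hypothesis of Proposition \ref{linear}. We therefore modify the equation, so that at large scales it becomes the first variation under ambient flows. Define
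\begin{gather*}
\mathcal M(Y)=(\H(u),\pi_uY)-\e^2\sum_{e,j}\int_{D_{e,j}}\mathfrak f_{e,j}\,\pi_{w_{e,j}}Y,\\
\mathcal C(Y)=\mathcal M(Y)-(\mathcal F,Y^\nu).
\end{gather*}
For functions $w,w'$ of scaled $C^1$ norm at most $C\delta\e$ we have
\begin{equation}\label{pi}
|\pi_wY-\pi_{w'}Y|\le C\big(\e^{-1}|w-w'|+|\nabla(w-w')|\big)\big(|Y|_0+\e|Y|_1\big).
\end{equation}
So Lemma \ref{J}(ii) applies to $\mathcal C$ with $b=C\delta(|\H(u)|+|\mathfrak f|)$, and $\|[\mathcal C^\sharp]_0\|_*\le\e^{1/3}$. The modified equations are
\begin{equation}\label{modified}
\mathcal F+\mathcal C^\sharp+\mathcal K_u^\sharp=0,\qquad\sigma_{e,j}=0.
\end{equation}

\subsection{Claim} {\em The equations {\rm(\ref{modified})} have a solution in $\mathcal O$.}
\medskip

Given $(u,q,\tau)\in\mathcal O$, put
$$
\Phi=\mathcal A(u,\tau)-\mathcal F-\mathcal C^\sharp-\mathcal K_u^\sharp=-H-\mathcal N+\mathcal E_u^\sharp-\mathcal C^\sharp.
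$$
We define $(u',q',\tau')$ by the linear system
\begin{gather*}
\mathcal A(u',\tau')=\Phi,\\
-\bar u'_{e,j}+\la q_e',n_{e,j}\ra+\tau_e'\big(a_{e,j}\ell(\tau_e)+b_{e,j}\big)+\varrho_{e,j}=0.
\end{gather*}
The image of $q\mapsto(\la q,n_{e,j}\ra)_j$ is the orthogonal complement of $a_e$. So the four equations at $e$ are equivalent to
$$
\gamma_e(u')=\ell_e\tau_e'+\varrho_e,\qquad\ell_e=\ell(\tau_e)+a_e\cdot b_e,\qquad\varrho_e=\sum_ja_{e,j}\varrho_{e,j},
$$
together with a formula for $q'_e$. That formula gives
\begin{equation}\label{q}
|q_e'|\le C\sum_j\big(|\bar u_{e,j}'|+\lambda|\tau_e'|+|\varrho_{e,j}|\big).
\end{equation}

We check the hypotheses of Proposition \ref{linear}. We have $\frac25\lambda\le\ell(\tau_e)\le10\lambda$. The families $\varrho_{e,j}$ have norm at most $C(\delta\|m\|_*+L\e)\le CL\e$, so $\|\varrho\|_*\le s_0$. By (\ref{N}) and (\ref{lower}), $\|[\Phi+H]_0\|_*\le C\e^{1/3}\le L^{-1}$.

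For the last hypothesis, let $Y,v,Z$ be as in Lemma \ref{green}. Inserting the definition of $\mathcal C$ and integrating by parts, we find
\begin{equation}\label{key}
(\Phi,v)=-(H+\mathcal N,v-Z^\nu)+(\mathsf S\tau,Z^\nu)+(u,\mathcal DZ)-\mathcal M(Z).
\end{equation}
By Lemma \ref{green}, the first two terms are at most $CL\lambda\e^2$ and $CL\lambda\e E$.

By (\ref{first}) and Taylor's formula for $\Gamma_Z$,
\begin{multline*}
\big|(\H(u),\pi_uZ)-(H,Z^\nu)-(u,\mathcal DZ)\big|\\
\le C(|\nabla u|^2,|Z|_1)+C(|u||\nabla u|,|Z|_2)+C(u^2,|Z|_3).
\end{multline*}
The first term on the right is at most $CE^2$, by Lemma \ref{green}(ii). The other two are at most $C\delta L(|u|,\omega)\le C\delta L\lambda\e^{2-1/20}\le\e^2$. Since $W$ is stationary, (\ref{quadrature}) and Lemma \ref{green}(ii) give $|(H,Z^\nu)|\le C\e^2$.

Finally, Proposition \ref{junction}(c) and Lemma \ref{green} give
$$
\e^2\sum_e\Big|\sum_j\int_{D_{e,j}}\mathfrak f_{e,j}\,\pi_{w_{e,j}}Z\Big|\le C\lambda^3E^2+CL\lambda^2\e E.
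$$
So (\ref{key}) yields $|(\Phi,v)|\le C\lambda^3E^2\le\lambda^4E^2$.

Proposition \ref{linear} and (\ref{q}) now show that $(u',q',\tau')$ exists, is unique, and satisfies
$$
\|\nabla u'\|_*+\|\tau'\|_*\le E,\qquad\|[u']_2\|_*+\e\|q'\|_*\le\lambda^C\e^2.
$$
We have defined a map from $\mathcal O$ to itself. Its graph is closed, by Proposition \ref{junction}(e) and uniqueness, so it is continuous. Schauder's theorem gives a fixed point, which solves (\ref{modified}).

\subsection{Claim} {\em For this solution, $\mathcal F=0$ and $u=w_{e,j}$ on every $D_{e,j}$.}
\medskip

Let $\Theta=\sup|\mathcal F|$. On $D_{e,j}$ we have $\H(u)-\H(w_{e,j})=\mathcal F$, and $u=w_{e,j}$ on the boundary. After rescaling, this is a linear equation for $u-w_{e,j}$ whose coefficients are uniformly close to those of the Laplacian. The $W^{2,4}$ estimate gives
\begin{equation}\label{uw}
\e^{-1}|u-w_{e,j}|+|\nabla(u-w_{e,j})|\le C\e\Theta.
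\end{equation}
We can write
$$
\mathcal C(Y)=(\mathcal F,\pi_uY-Y^\nu)+\e^2\sum_{e,j}\int_{D_{e,j}}\mathfrak f_{e,j}\,(\pi_uY-\pi_{w_{e,j}}Y).
$$
Since $|\mathfrak f|\le C\delta/\e$, the estimates (\ref{pi}) and (\ref{uw}) show that Lemma \ref{J}(ii) applies to $\mathcal C$ with $b=C\delta\Theta$.

There is $Y_0\in\mathfrak K$ such that $\mathcal K_u(Y)=\int\la\mathsf AY_0,Y\ra$ for all $Y$. Put $\|Y_0\|^2=\int\la\mathsf AY_0,Y_0\ra$. Then (\ref{modified}) gives $\Theta\le C\delta\Theta+C\|Y_0\|$, so $\Theta\le C\|Y_0\|$.

Now pair the first equation in (\ref{modified}) with $Y_0^\nu$, and put $Y_1=\mathsf J(Y_0^\nu)$. We obtain
$$
0=\mathcal M(Y_0)+\mathcal C(Y_1-Y_0)+\int_M\la\mathsf AY_0,Y_1\ra.
$$
The first term vanishes by (\ref{first}) and Proposition \ref{junction}(c), because $Y_0$ is a Killing field. By Lemma \ref{J}(i), the other two add up to $(1+O(\e^2))\|Y_0\|^2$. Hence $Y_0=0$ and $\Theta=0$. The claim follows from (\ref{uw}).
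\medskip

The graph of $u$ over the complement of the discs is minimal. By Proposition \ref{junction}(a), the graph of $u$ agrees with each $\Sigma_e$ along a collar. Replacing the graphs over the discs by the surfaces $\Sigma_e$, we obtain a closed immersed minimal surface. It is smooth by elliptic regularity.

Let $\Sigma_\e$ be any connected component of it, as an abstract surface, and let $\mathscr S_\e$ be the set of sheets it involves. The function $u$ tends to zero in $C^1$, and each sheet carries at most $C\e^{-2}$ discs. The conclusion follows from Proposition \ref{junction}(d).
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Suppose first that $V=V_f$ is nondegenerate, with $f>0$. Apply Theorem \ref{gluing} to each system $W_k$ of Proposition \ref{systems}. For fixed $k$ the areas of the leaves are bounded below. Taking $\e$ small enough in terms of $k$, and using a countable dense set of functions $F$, we obtain closed, connected, immersed minimal surfaces $\Sigma_k$ such that
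$$
\lim_{k\to\infty}\frac1{\area(\Sigma_k)}\int_{\Sigma_k}(F-\overline F)=0
$$
for every continuous $F$.

Let $V'$ be a subsequential limit of $|\Sigma_k|/\area(\Sigma_k)$. Then $\int F\,dV'=\int\overline F\,d\|V'\|$ for all $F$. This means that $V'=f(x,\nu)\,d\nu\,d\mathsf m(x)$ for a measure $\mathsf m$ on $M$. Both $V'$ and $V_f$ are stationary, so in the sense of distributions
$$
0=\dv(\mathsf m\,\mathsf T_f)=\mathsf T_f\nabla\mathsf m.
$$
The tensor $\mathsf T_f$ is positive definite and $M$ is connected. Hence $\mathsf m$ is a constant multiple of the volume measure, and $V'=V_f$. So $|\Sigma_k|/\area(\Sigma_k)\to V_f$. Since $\|V_f\|$ has full support, $\Sigma_k\to M$ in the Hausdorff distance.

By Proposition \ref{smoothing}, the varifolds just treated are dense among the stationary varifolds of mass one. Weak convergence of probability measures on $G_2(M)$ is metrizable, and a diagonal argument gives the general case.
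\end{proof}

\end{document}
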